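\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}

\newcommand\E{\mathop{\mathbb{E}}}
\newcommand\eps{\varepsilon}
\newcommand\card[1]{\left|#1\right|}
\newcommand\norm[1]{\|#1\|}
\newcommand\inner[2]{\langle #1,#2\rangle}
\newcommand\supp{{\sf supp}}
\newcommand\T{\mathrm{T}}
\newcommand\Id{\mathrm{Id}}
\newcommand\Pj{\mathrm{P}}

\title{A Short Proof of the Stability Theorem for $3$-wise Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu$ be a pairwise connected distribution over $\Sigma\times\Gamma\times\Phi$ with no non-trivial embedding into $(\mathbb{Z},+)$. Bhangale, Khot and Minzer proved that if $1$-bounded functions $f,g,h$ satisfy
\[
\Big|\E_{(x,y,z)\sim\mu^{\otimes n}}[f(x)g(y)h(z)]\Big|\geq\eps,
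\]
then $f$ is $\delta$-correlated with a character of a finite Abelian group times a function of degree $d$. We give a short proof of this theorem, whose only non-elementary ingredient is the hypercontractive inequality. The proof also improves the bounds $d={\sf poly}(1/\eps)$ and $\delta=2^{-{\sf poly}(1/\eps)}$ to $d=O(\log(1/\eps))$ and $\delta=\eps^{O(1)}$, which are optimal up to the implied constants.

The main observation is that the Cauchy--Schwarz inequality alone yields a Markov chain on words over $\Sigma$ that enforces all the relations of the group, including commutativity. This replaces both the induction on $n$ in the original proof and the inverse theorem for the swap norm in later work. What remains is a direct product test with independent queries, which we analyze in under a page.
\end{abstract}

\section{Introduction}

\subsection{The Inverse Problem for $3$-wise Correlations}
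Fix finite alphabets $\Sigma,\Gamma,\Phi$ and a distribution $\mu$ on their product. Suppose that $f\colon\Sigma^n\to\mathbb{C}$, $g\colon\Gamma^n\to\mathbb{C}$ and $h\colon\Phi^n\to\mathbb{C}$ have absolute value at most $1$, and that
\begin{equation}\label{eq:corr}
\Big|\E_{(x,y,z)\sim\mu^{\otimes n}}[f(x)g(y)h(z)]\Big|\geq\eps
\end{equation}
for some $\eps>0$ that does not shrink with $n$. What does this tell us about $f$? The question arises in the study of satisfiable constraint satisfaction problems and in additive combinatorics; see Minzer's survey~\cite{Minzer}.

Under a strong connectivity assumption on $\mu$, Mossel~\cite{Mossel} showed that $f$ must have noticeable weight on low degrees. Bhangale, Khot and Minzer~\cite{BKM1,BKM2} showed that the only obstruction to this conclusion is the following structure.

\begin{definition}
An \emph{embedding} of $\mu$ into an Abelian group $(H,+)$ is a triple of maps $\sigma,\gamma,\phi$ from $\Sigma,\Gamma,\Phi$ to $H$ such that $\sigma(x)+\gamma(y)+\phi(z)=0$ on $\supp(\mu)$. It is \emph{trivial} if all three maps are constant.
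\end{definition}

Given an embedding and characters $\chi_1,\ldots,\chi_n\in\widehat H$, the functions $\prod_i\chi_i(\sigma(x_i))$, $\prod_i\chi_i(\gamma(y_i))$ and $\prod_i\chi_i(\phi(z_i))$ multiply to $1$ on the support of $\mu^{\otimes n}$, and they typically have high degree. The main theorem of~\cite{BKM4} says that, under mild assumptions, these examples and low-degree functions together account for~\eqref{eq:corr}. One of the assumptions is the following.

\begin{definition}
We call $\mu$ \emph{pairwise connected} if the support of each of its three two-coordinate marginals, viewed as a bipartite graph on the two alphabets, is connected.
\end{definition}

\subsection{Main Results}

\subsubsection{The Stability Theorem with Polynomial Bounds}
We prove the theorem of~\cite{BKM4} in the following form.

\begin{thm}\label{thm:main}
For all $m\in\mathbb{N}$ and $\alpha>0$ there are $r=r(m)$ and $C=C(m,\alpha)$ with the following property. Let $\mu$ be a distribution over $\Sigma\times\Gamma\times\Phi$ such that:
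\begin{enumerate}
\item every atom of $\mu$ has probability at least $\alpha$;
\item $\card{\Sigma},\card{\Gamma},\card{\Phi}\leq m$;
\item $\mu$ is pairwise connected;
\item every embedding of $\mu$ into $(\mathbb{Z},+)$ is trivial.
\end{enumerate}
Then $\mu$ has an embedding $(\sigma,\gamma,\phi)$ into an Abelian group $H$ of size at most $r$ for which the following holds. Whenever $0<\eps\leq 1/2$ and $1$-bounded functions $f,g,h$ satisfy~\eqref{eq:corr}, there are $\chi_1,\ldots,\chi_n\in\widehat H$ and a function $L\colon\Sigma^n\to\mathbb{C}$ of degree at most $d=C\log(1/\eps)$ with $\norm{L}_2\leq 1$ such that
\[
\Big|\E_{x\sim\mu_x^{\otimes n}}\Big[f(x)L(x)\prod_{i=1}^n\chi_i(\sigma(x_i))\Big]\Big|\geq\delta=\eps^{C}.
\]
\end{thm}

Larger values of $\eps$ are covered by the case $\eps=1/2$, and the analogous statements for $g$ and $h$ follow by symmetry. In~\cite{BKM4} the same conclusion is proved with $d={\sf poly}(1/\eps)$ and $\delta=2^{-{\sf poly}(1/\eps)}$. It is an input to several later works, such as~\cite{BKM3AP,BKM5,BKLMcount}.

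The bounds in Theorem~\ref{thm:main} are optimal up to the value of $C$. Taking $f\equiv\eps$ and $g\equiv h\equiv 1$ shows that $\delta\leq\eps$ is necessary. For the degree, let $x,y$ be uniform signs with $\E[xy]=1/2$, and let $z$ be an independent uniform sign. The support is full, so all embeddings are trivial. The functions $f=x_1\cdots x_t$, $g=y_1\cdots y_t$ and $h\equiv1$ have correlation $2^{-t}$, while $f$ is orthogonal to every function of degree less than $t$.

\subsubsection{A Direct Product Theorem for Independent Sets}
The last step of the proof combines local characters into a global one. Write $I\subseteq_\beta[n]$ for a random set containing each element independently with probability $\beta$. For strings $\chi\in X^I$ and $\chi'\in X^J$, let $\Delta(\chi,\chi')$ be the number of $i\in I\cap J$ with $\chi_i\neq\chi'_i$.

\begin{thm}\label{thm:dp}
Let $\beta,\lambda\in(0,1)$, let $0<\xi\leq1/2$, and let $X$ be a finite set. Suppose that each $I\subseteq[n]$ is given a string $\chi^I\in X^I$ and a weight $W(I)\in[0,1]$, and that for independent $I,J\subseteq_\beta[n]$,
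\[
\E_{I,J}\big[W(I)\lambda^{\Delta(\chi^I,\chi^J)}\big]\geq\xi.
\]
Then some $\chi\in X^n$ satisfies $\E_{I}\big[W(I)2^{-\Delta(\chi^I,\chi)}\big]\geq\xi^{C}$, where $C$ depends only on $\beta$ and $\lambda$.
\end{thm}

\subsection{Relation to Earlier Proofs}
The proof in~\cite{BKM4} first constructs and saturates a ``master embedding''. It then uses a long induction on $n$ to discard the part of $f$ that is far from being a function of this embedding. Finally, it proves a restriction inverse theorem by means of a direct product test with correlated queries, whose analysis uses small-set expansion on the multi-slice.

The closest later work is by Bhangale, Khot, Liu and Minzer~\cite{BKLM6}. They reduce~\eqref{eq:corr} to a lower bound on a \emph{swap norm}, prove an inverse theorem for this norm by an increment argument, and again finish with a restriction inverse theorem. Their result allows embeddings into $\mathbb{Z}$, a case that we do not treat. It gives a general product function in place of the character, with $d$ exponential and $1/\delta$ doubly exponential in ${\sf poly}(1/\eps)$. They remark that $\delta$ might be polynomial in $\eps$. Theorem~\ref{thm:main} confirms this when there are no non-trivial embeddings into $\mathbb{Z}$.

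We use no result from these papers, but we do use several of their ideas, and prove the versions that we need.
\begin{itemize}
\item The path trick (Lemma~\ref{lem:path}) comes from~\cite{BKM1}. Applying it three times, in a way that makes it possible to swap symbols, comes from~\cite{BKLM6}.
\item Comparing Markov chains through their spectral gaps (Lemma~\ref{lem:compare}) is done in~\cite{BKM4}, following~\cite{Mossel}.
\item Restrictions that change the measure, small-set expansion and direct product testing are used for the same purposes as here in~\cite{BKM3,BKM4}.
\item The proof of Theorem~\ref{thm:dp} combines dependent random choice~\cite{FS} with plurality decoding, as in~\cite{DG,IKW}.
\end{itemize}
In a related spirit, Braverman and Minzer~\cite{BM} recently turned combinatorial identities into Cauchy--Schwarz arguments to prove parallel repetition for XOR games.

There are two new points. First, we use all closed walks in the path trick, and not only those that give swaps. This takes us directly to Fourier analysis over $H$, so that no inverse theorem for the swap norm is needed. Second, we arrange the final steps so that the two queries of the direct product test are independent.

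\subsection{High Level Overview of the Proof of Theorem~\ref{thm:main}}

\paragraph{Step 1: Presenting the group by moves on words.}
View $\mu$ as a bipartite graph on $\Gamma\cup\Phi$ with edges labeled by $\Sigma$. A closed walk has a word $u$ of odd-step labels and a word $v$ of even-step labels, and every embedding gives $u$ and $v$ the same sum. We define $H$ by these relations. After adding a fixed padding, two words with the same sum in $H$ can be transformed into each other by swapping letters and replacing such a $u$ by $v$. This is done in Section~\ref{sec:group}.

\paragraph{Step 2: Realizing the moves by a Markov chain.}
Consider a random walk with $2k$ steps, and the Markov chain that resamples $u$ given $v$ and the endpoints. By Cauchy--Schwarz, $F(u)=f(u_1)\cdots f(u_k)$ has noticeable stability under this chain. A walk that keeps going out and back has $u=v$, so the chain can replace $u$ by $v$ for every closed walk. After some preprocessing of $\mu$, swaps also come from closed walks. This is done in Section~\ref{sec:path}.

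\paragraph{Step 3: Finding local characters.}
Up to a polynomial loss, stability under a lazy chain depends only on the connected components of the chain. We may therefore pass to a chain that resamples a word given its sum in $H$, on a random set $I$ of coordinates. Parseval's identity over $H^I$ and small-set expansion then give a character $\chi^I$ that correlates with the restrictions of $f$ to $I$. It does not depend on the values fixed outside $I$. This is done in Section~\ref{sec:local}.

\paragraph{Step 4: Passing to a global character.}
Each $\chi^I$ defines a projection that retains a noticeable part of $f$. Two such projections are nearly orthogonal unless their characters nearly agree, so Theorem~\ref{thm:dp} applies. This is done in Sections~\ref{sec:global} and~\ref{sec:dp}.

\section{Preliminaries}

\paragraph{Notations.}
We fix $\mu,f,g,h,\eps$ as in Theorem~\ref{thm:main}. The marginals $\mu_x,\mu_y,\mu_z$ have full support, by pairwise connectedness. A \emph{constant} is a positive number depending only on $m$ and $\alpha$, and the same dependence is allowed in $O(\cdot)$. Up to renaming symbols there are finitely many possible supports, so any finite quantity determined by $\supp(\mu)$ is bounded in terms of $m$.

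Inner products are $\inner{F}{F'}=\E[F\overline{F'}]$. We write $\overline I=[n]\setminus I$, and $F_{\overline I\to\tilde x}$ denotes $F$ with the coordinates outside $I$ fixed to $\tilde x$. For self-adjoint operators, $A\preceq B$ means that $B-A$ is positive semi-definite. If $0\preceq A\preceq B$ then $A^{\otimes n}\preceq B^{\otimes n}$, as one sees by replacing one factor at a time.

\subsection{Noise and Small-set Expansion}
A function on a product space has degree at most $d$ if it is a sum of functions of at most $d$ coordinates each. Write $F=\sum_jF^{=j}$ for the orthogonal decomposition by degree. The noise operator $\T_\rho\psi=\rho\psi+(1-\rho)\E[\psi]$ satisfies $\T_\rho^{\otimes n}F=\sum_j\rho^jF^{=j}$. The one external result that we need is the following.

\begin{thm}[{General Hypercontractivity Theorem~\cite[Chapter 10]{ODonnell}}]\label{thm:hc}
Let $(\Omega,\nu)$ be a finite probability space in which every point has probability at least $\eta$. If $t>2$ and $0\leq\rho\leq(t-1)^{-1/2}\eta^{1/2-1/t}$, then $\norm{\T_\rho^{\otimes n}p}_2\leq\norm{p}_{t/(t-1)}$ for all $p\colon\Omega^n\to\mathbb{R}$.
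\end{thm}

We use it through a standard consequence: if two randomized colorings agree with noticeable probability on a noisy pair of points, then some color is used with noticeable probability.

\begin{lemma}\label{lem:sse}
For every $\eta\in(0,1)$ there is $c\in(0,1)$ such that the following holds. Let $\nu$ be a distribution over $\Omega_1\times\Omega_2$ giving every point probability at least $\eta$. Let $p_\chi\colon\Omega_1^n\to[0,1]$ and $q_\chi\colon\Omega_2^n\to[0,1]$ be finite families with $\sum_\chi p_\chi\leq1$ and $\sum_\chi q_\chi\leq1$ pointwise. Then
\[
\sum_\chi\E_{(\omega_1,\omega_2)\sim\nu^{\otimes n}}[p_\chi(\omega_1)q_\chi(\omega_2)]\leq\max_\chi\big(\E[p_\chi]\big)^{c}.
\]
\end{lemma}
\begin{proof}
For $\psi\colon\Omega_1\to\mathbb{R}$ let $R\psi(\omega_2)=\E[\psi(\omega_1)\mid\omega_2]$. We can write $\nu$ as $\eta$ times the product of its marginals, plus $1-\eta$ times another distribution with the same marginals. Hence $\norm{R\psi}_2\leq(1-\eta)\norm{\psi}_2$ whenever $\E[\psi]=0$. Since $R$ preserves constants and expectations, it follows that $R^*R\preceq\T_{1-\eta}^2$.

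Choose $t>2$ so close to $2$ that Theorem~\ref{thm:hc} applies with $\rho=1-\eta$, and put $c=1/2-1/t$. As $0\leq p_\chi\leq1$,
\[
\norm{R^{\otimes n}p_\chi}_2^2\leq\norm{\T_{1-\eta}^{\otimes n}p_\chi}_2^2\leq\norm{p_\chi}_{t/(t-1)}^2\leq\big(\E[p_\chi]\big)^{1+2c}.
\]
Both $\sum_\chi\norm{q_\chi}_2^2$ and $\sum_\chi\E[p_\chi]$ are at most $1$. By Cauchy--Schwarz,
\[
\sum_\chi\inner{R^{\otimes n}p_\chi}{q_\chi}\leq\Big(\sum_\chi\big(\E[p_\chi]\big)^{1+2c}\Big)^{1/2}\leq\max_\chi\big(\E[p_\chi]\big)^c.\qedhere
\]
\end{proof}

\subsection{Markov Chains}
A reversible Markov chain $A$ on $(\Omega,\nu)$ is given by a symmetric distribution on pairs $(u,u')$ with both marginals $\nu$. We call a pair of positive probability a \emph{transition}. The \emph{components} of $A$ are those of the graph formed by its transitions. We also write $A$ for the self-adjoint operator $A\psi(u)=\E[\psi(u')\mid u]$.

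\begin{lemma}\label{lem:compare}
Let $A,B$ be reversible chains on $(\Omega,\nu)$, where $\nu$ has full support. Suppose that:
\begin{enumerate}
\item $A\succeq0$, and every transition $(u,u')$ of $A$ has probability at least $\eta$;
\item $B\succeq\frac12\Id$, and every transition of $B$ stays inside a component of $A$.
\end{enumerate}
Then every $F\colon\Omega^n\to\mathbb{C}$ with $\norm{F}_2\leq1$ satisfies $\inner{F}{B^{\otimes n}F}\geq\inner{F}{A^{\otimes n}F}^{\card{\Omega}/\eta}$.
\end{lemma}
\begin{proof}
Put $c=\eta/\card{\Omega}$. Let $\Pi$ be the orthogonal projection onto the functions that are constant on each component of $A$, and let $\Pi^\perp=\Id-\Pi$. Both $A$ and $B$ fix these functions, so both commute with $\Pi$. In particular $B\succeq\Pi+\frac12\Pi^\perp$.

Take $\psi$ with $\Pi\psi=0$. Two points $v,v'$ in the same component are joined by a simple path of at most $\card{\Omega}$ transitions. Cauchy--Schwarz along this path gives
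\[
\card{\psi(v)-\psi(v')}^2\leq\frac1c\E_{(u,u')\sim A}\card{\psi(u)-\psi(u')}^2=\frac2c\inner{\psi}{(\Id-A)\psi}.
\]
If $v\sim\nu$ and $v'$ is resampled from $\nu$ within the component of $v$, the left hand side has expectation $2\norm{\psi}_2^2$. Thus $A\preceq\Pi+(1-c)\Pi^\perp$.

Expand $(\Pi+\Pi^\perp)^{\otimes n}F$, and let $F_j$ be the sum of the terms with exactly $j$ factors $\Pi^\perp$. Then $\sum_j\norm{F_j}_2^2\leq1$. By Jensen's inequality and $(1-c)^{1/c}\leq1/2$,
\[
\inner{F}{A^{\otimes n}F}^{1/c}\leq\Big(\sum_j(1-c)^j\norm{F_j}_2^2\Big)^{1/c}\leq\sum_j2^{-j}\norm{F_j}_2^2\leq\inner{F}{B^{\otimes n}F}.\qedhere
\]
\end{proof}

\section{On Closed Walks, Embeddings and Moves on Words}\label{sec:group}
In this section we construct the group $H$ and describe combinatorially when two words have the same sum in it.

\subsection{Defining the Embedding}
The \emph{graph of $\mu$} is the bipartite multigraph on $\Gamma\sqcup\Phi$ in which each atom $(x,y,z)$ is an edge between $y$ and $z$, labeled by $x$. It is connected. We write a walk with $2k$ steps starting in $\Gamma$ as
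\begin{equation}\label{eq:walk}
y_0\xrightarrow{u_1}z_1\xrightarrow{v_1}y_1\xrightarrow{u_2}z_2\xrightarrow{v_2}\cdots\xrightarrow{u_k}z_k\xrightarrow{v_k}y_k,
\end{equation}
and call $u=u_1\cdots u_k$ and $v=v_1\cdots v_k$ its \emph{label words}. If $y_k=y_0$, we call the pair $(u,v)$ a \emph{cycle} of $\mu$.

For a word $u$ over $\Sigma$, let $[u]\in\mathbb{Z}^\Sigma$ record how many times each letter occurs in it. Let $\Lambda$ be the subgroup generated by the vectors $[u]-[v]$ over all cycles $(u,v)$. Fix a letter $x^\star\in\Sigma$ and define
\[
H=\mathbb{Z}^\Sigma/(\Lambda+\mathbb{Z}[x^\star]).
\]
Let $\sigma(u)$ be the image of $[u]$ in $H$, so that $\sigma(u)=\sum_j\sigma(u_j)$. Note that $\sigma(x^\star)=0$ and that $\sigma(\Sigma)$ generates $H$.

\begin{lemma}\label{lem:group}
The map $\sigma\colon\Sigma\to H$ is part of an embedding $(\sigma,\gamma,\phi)$ of $\mu$. The group $H$ is finite, and its size is bounded in terms of $m$.
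\end{lemma}
\begin{proof}
Give a step with label $x$ the value $\sigma(x)$ if it goes from $\Gamma$ to $\Phi$, and the value $-\sigma(x)$ otherwise. By the definition of $\Lambda$, the values along a closed walk sum to $0$. Hence the sum along a walk from a fixed vertex of $\Gamma$ to a vertex $t$ depends only on $t$; call it $\tau(t)$. Every atom $(x,y,z)$ satisfies $\tau(z)=\tau(y)+\sigma(x)$, so we may take $\gamma=\tau|_\Gamma$ and $\phi=-\tau|_\Phi$.

The group $H$ is finitely generated. If it were infinite, it would have a non-zero homomorphism to $\mathbb{Z}$. This homomorphism vanishes on $\sigma(x^\star)$ but not on all of $\sigma(\Sigma)$, so it would give a non-trivial embedding of $\mu$ into $\mathbb{Z}$. Thus $H$ is finite, and it is determined by $\supp(\mu)$ and $x^\star$.
\end{proof}

This is the only use of the fourth assumption in Theorem~\ref{thm:main}.

\subsection{Words with the Same Sum}
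\begin{definition}
A \emph{move} on a word either swaps two adjacent letters, or replaces a block $u$ of consecutive letters by $v$, where $(u,v)$ is a cycle of $\mu$. We write $\approx$ for the equivalence relation generated by the moves.
\end{definition}

Moves preserve length, and $\approx$ is compatible with concatenation.

\begin{lemma}\label{lem:pad}
For every $\ell$ there is a word $w^\star$ such that $uw^\star\approx u'w^\star$ for all $u,u'\in\Sigma^\ell$ with $\sigma(u)=\sigma(u')$.
\end{lemma}
\begin{proof}
Consider one such pair, so that $[u]-[u']\in\Lambda+\mathbb{Z}[x^\star]$. The entries of $[u]-[u']$ sum to zero, as do the entries of every vector in $\Lambda$. Hence $[u]-[u']\in\Lambda$, and we can write it as a signed sum of generators. Concatenate the words of the corresponding cycles, exchanging the two words of a cycle when its sign is negative. This gives words $v\approx v'$ with $[u]-[u']=[v']-[v]$. Now $uv$ is a permutation of $u'v'$, so
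\[
uv\approx u'v'\approx u'v.
\]
Let $w^\star$ be the concatenation of the words $v$ obtained for all pairs. For a given pair, we move its word $v$ to the front of $w^\star$, apply the relation above, and move $v$ back.
\end{proof}

\section{The Path Trick: From Correlations to a Markov Chain on Words}\label{sec:path}
The goal of this section is Lemma~\ref{lem:chain}, which realizes all the moves in a single chain under which a product of copies of $f$ is stable.

\subsection{The Path Trick}
Sample the walk~\eqref{eq:walk} by choosing $y_0\sim\mu_y$, and then choosing each edge from $\mu$ conditioned on the current vertex. Each walk has probability at least $\alpha^{2k}$. We run an independent walk on each of the $n$ coordinates.

\begin{lemma}\label{lem:path}
For any distribution $\mu$ and $1$-bounded $f,g,h$ satisfying~\eqref{eq:corr}, and any $k\geq 1$,
\[
\E\Big[g(y_0)\,\overline{g(y_k)}\prod_{j=1}^kf(u_j)\overline{f(v_j)}\Big]\geq\eps^{2k}.
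\]
\end{lemma}
\begin{proof}
Define $M\colon L_2(\mu_z^{\otimes n})\to L_2(\mu_y^{\otimes n})$ by $M\psi(y)=\E[f(x)\psi(z)\mid y]$. Its adjoint is $M^*\psi(z)=\E[\overline{f(x)}\psi(y)\mid z]$. By~\eqref{eq:corr} we have $\card{\inner{h}{M^*\overline g}}\geq\eps$, so $\inner{MM^*\overline g}{\overline g}\geq\eps^2$. The operator $MM^*$ is positive semi-definite and $\norm{g}_2\leq1$, so Jensen's inequality in an eigenbasis gives $\inner{(MM^*)^k\overline g}{\overline g}\geq\eps^{2k}$. This inner product is the expectation in the statement.
\end{proof}

We first use the lemma to make every label available at the vertices where we will need it.

\begin{lemma}\label{lem:prep}
There are alphabets $\tilde\Gamma\supseteq\Gamma$ and $\tilde\Phi\supseteq\Phi$, and a distribution $\tilde\mu$ over $\Sigma\times\tilde\Gamma\times\tilde\Phi$ whose atoms have at least constant probability, such that:
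\begin{enumerate}
\item $\tilde\mu_x=\mu_x$ and $\supp(\mu)\subseteq\supp(\tilde\mu)$;
\item in the graph of $\tilde\mu$, each vertex of $\tilde\Gamma$ and each vertex of $\Phi$ meets an edge of every label;
\item $\big|\E_{\tilde\mu^{\otimes n}}[f\tilde g\tilde h]\big|\geq\eps^{4m^2}$ for some $1$-bounded $\tilde g,\tilde h$.
\end{enumerate}
\end{lemma}
\begin{proof}
Permute the roles of the coordinates, so that walks start in $\Sigma$, alternate between $\Sigma$ and $\Phi$, and carry labels in $\Gamma$. Apply Lemma~\ref{lem:path} with $k=m$. Averaging over the last step replaces its two factors by a $1$-bounded function of the preceding vertex. Let $\mu'$ be the joint distribution of the starting vertex, the sequence of the first $2m-1$ labels, and the vertex reached after $2m-1$ steps. It is a distribution over $\Sigma\times\tilde\Gamma\times\Phi$, where $\tilde\Gamma$ is the set of label sequences that occur. It has $\mu'_x=\mu_x$, and under it $f$ has correlation at least $\eps^{2m}$ with two $1$-bounded functions.

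Identify $y\in\Gamma$ with $(y,\ldots,y)$. Walks that go back and forth along one edge show that $\supp(\mu)\subseteq\supp(\mu')$. The graph between $\Sigma$ and $\Phi$ is connected and $\card{\Sigma}\leq m$. So any $x\in\Sigma$ and $z\in\Phi$ are joined by a path with at most $2m-1$ steps, and hence by a walk with exactly $2m-1$ steps. Thus every pair in $\Sigma\times\Phi$ occurs in $\mu'$.

The graph of $\mu'$ between $\Sigma$ and $\tilde\Gamma$ is connected, because it contains the connected graph of $\mu$ between $\Sigma$ and $\Gamma$, and every new symbol has a neighbor in $\Sigma$. Repeat the construction for $\mu'$, with walks that start in $\Sigma$, alternate between $\Sigma$ and $\tilde\Gamma$, and carry labels in $\Phi$. In the resulting distribution $\tilde\mu$ every pair in $\Sigma\times\tilde\Gamma$ occurs. So does every pair in $\Sigma\times\Phi$, since $\supp(\mu')\subseteq\supp(\tilde\mu)$. The correlation is at least $(\eps^{2m})^{2m}$, and each atom has probability at least $\alpha^{4m^2}$.
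\end{proof}

\subsection{The Chain on Words}
We write a point of $(\Sigma^k)^n$ as $u=(u_1,\ldots,u_k)$ with $u_j\in\Sigma^n$, and put
\[
F(u)=f(u_1)f(u_2)\cdots f(u_k).
\]

\begin{lemma}\label{lem:chain}
For every $k=O(1)$ there are a distribution $\nu$ over $\Sigma^k$ and a reversible chain $A\succeq0$ on $(\Sigma^k,\nu)$ such that:
\begin{enumerate}
\item every word in $\Sigma^k$ and every transition of $A$ has at least constant probability, and the first letter of a word drawn from $\nu$ has distribution $\mu_x$;
\item words in $\Sigma^k$ that are equivalent under $\approx$ lie in the same component of $A$;
\item $\inner{F}{A^{\otimes n}F}\geq\eps^{O(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the random walk~\eqref{eq:walk} in the graph of $\tilde\mu$. Let $\nu$ be the distribution of $u$, and put $\Theta=(y_0,v,y_k)$. A transition of $A$ is generated by sampling $\Theta$, and then two independent words $u,u'$ conditioned on $\Theta$. This chain is reversible and positive semi-definite, with
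\[
\inner{F}{A^{\otimes n}F}=\E_\Theta\big|\E[F(u)\mid\Theta]\big|^2.
\]
Apply Lemma~\ref{lem:path} to $\tilde\mu,f,\tilde g,\tilde h$. The expression inside the expectation there is $F(u)$ times a $1$-bounded function of $\Theta$. The third item follows by Cauchy--Schwarz.

An \emph{excursion} from $y\in\tilde\Gamma$ goes along an edge and returns along the same edge. It appends the same letter to both label words, and by Lemma~\ref{lem:prep} this letter can be chosen freely. Using only excursions, we see that every word has positive probability under $\nu$. The first item follows, since every walk has at least constant probability and $\tilde\mu_x=\mu_x$.

For the second item, let $(u,v)$ be a cycle of $\tilde\mu$ given by a closed walk at $y$, and let $w,w'$ be words such that $wuw'$ has length $k$. Consider two walks from $y$ to $y$.
\begin{itemize}
\item The first makes excursions spelling $w$, follows the closed walk, and then makes excursions spelling $w'$. Its label words are $wuw'$ and $wvw'$.
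\item The second makes excursions spelling $wvw'$. Both of its label words are $wvw'$.
\end{itemize}
Both walks have $\Theta=(y,wvw',y)$, so $(wuw',wvw')$ is a transition of $A$.

It remains to see that every move is of this form. Every cycle of $\mu$ is a cycle of $\tilde\mu$. For swaps, take $x,x'\in\Sigma$ and any $z\in\Phi$. By Lemma~\ref{lem:prep}, $z$ meets edges labeled $x$ and $x'$, say with other endpoints $y$ and $y'$. The closed walk
\[
y\xrightarrow{x}z\xrightarrow{x'}y'\xrightarrow{x'}z\xrightarrow{x}y
\]
shows that $(xx',x'x)$ is a cycle of $\tilde\mu$.
\end{proof}

\section{A Local Structural Result for $f$}\label{sec:local}
For $I\subseteq[n]$ and $\chi\in\widehat H^I$, let $\chi\circ\sigma$ be the function $\prod_{i\in I}\chi_i(\sigma(x_i))$. Define an orthogonal projection $\Pj_\chi$ on $L_2(\Sigma^n,\mu_x^{\otimes n})$ as a tensor product. Its $i$-th factor is the projection onto the unit vector $\chi_i\circ\sigma$ if $i\in I$, and the identity otherwise. Thus
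\[
\norm{\Pj_\chi f}_2^2=\E_{\tilde x\sim\mu_x^{\overline I}}\big|\inner{f_{\overline I\to\tilde x}}{\chi\circ\sigma}\big|^2.
\]

\begin{lemma}\label{lem:local}
There is a constant $\beta\in(0,1/2]$ such that
\[
\E_{I\subseteq_\beta[n]}\Big[\max_{\chi\in\widehat H^I}\norm{\Pj_\chi f}_2^2\Big]\geq\eps^{O(1)}.
\]
\end{lemma}
\begin{proof}
Let $s=\card{H}$. Since $\sigma(\Sigma)$ contains $0$ and generates $H$, for each $a\in H$ we can fix a word $w_a\in\Sigma^s$ with $\sigma(w_a)=a$. Take $w^\star$ from Lemma~\ref{lem:pad} with $\ell=2s+1$, and let $k$ be $2s+1$ plus the length of $w^\star$. These choices depend only on $\supp(\mu)$, so $k=O(1)$. Take $\nu$ and $A$ from Lemma~\ref{lem:chain}.

\paragraph{Changing the chain.}
Let $\kappa$ be the distribution of the word
\[
x\,w_a\,w_b\,w^\star\in\Sigma^k,
\]
where $x\sim\mu_x$ and uniform $a,b\in H$ are independent. Put $S=\sigma(x)+a+b$, which is a function of the word and is uniform on $H$. Choose a constant $\beta$ such that $\nu(u)\geq2\beta$ for all $u$, and write
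\[
\nu=\beta\kappa+(1-\beta)\nu'.
\]
Then $(1-\beta)\nu'\geq\nu/2$ pointwise, so $\nu'$ gives every word probability at least $\beta$. The first letter has distribution $\mu_x$ under both $\nu$ and $\kappa$, and hence also under $\nu'$.

Define a reversible chain $B$ on $(\Sigma^k,\nu)$ as follows. With probability $1-\beta$, take $u=u'\sim\nu'$. With probability $\beta$, sample $S$ uniformly, and then sample $u,u'$ independently from $\kappa$ conditioned on $S$. The second case makes a non-negative contribution to $\inner{\psi}{B\psi}$, so
\[
\inner{\psi}{B\psi}\geq(1-\beta)\E_{\nu'}\card{\psi}^2\geq\tfrac12\norm{\psi}_2^2.
\]
By Lemma~\ref{lem:pad}, every transition $(u,u')$ of $B$ has $u\approx u'$, so it stays inside a component of $A$. Lemmas~\ref{lem:compare} and~\ref{lem:chain} now give $\inner{F}{B^{\otimes n}F}\geq\eps^{O(1)}$. Letting $I$ be the set of coordinates on which the second case occurs, this reads
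\begin{equation}\label{eq:stable}
\E_{I\subseteq_\beta[n]}\ \E_{\tilde u\sim\nu'^{\overline I}}\ \E_{S\in H^I}\Big|\E_{\kappa^I}\big[F_{\overline I\to\tilde u}\mid S\big]\Big|^2\geq\eps^{O(1)}.
\end{equation}

\paragraph{The Fourier expansion.}
Fix $I$ and $\tilde u$, and split $\tilde u$ as $\omega_1=(\tilde u_1,\ldots,\tilde u_{s+1})$ and $\omega_2=(\tilde u_{s+2},\ldots,\tilde u_k)$. Under $\kappa^I$ we have independent $x\sim\mu_x^I$ and $a,b\in H^I$. The product form of $F$ gives
\[
F_{\overline I\to\tilde u}=f_{\overline I\to\tilde u_1}(x)\,G_{\omega_1}(a)\,G'_{\omega_2}(b).
\]
Here $G_{\omega_1}$ collects the factors $2,\ldots,s+1$, and $G'_{\omega_2}$ collects the remaining ones. Both are $1$-bounded functions on $H^I$. By independence, the Fourier coefficient of $S\mapsto\E[F_{\overline I\to\tilde u}\mid S]$ at $\chi\in\widehat H^I$ is
\[
\E\big[F_{\overline I\to\tilde u}\,\overline{\chi(S)}\big]=\inner{f_{\overline I\to\tilde u_1}}{\chi\circ\sigma}\,\widehat{G_{\omega_1}}(\chi)\,\widehat{G'_{\omega_2}}(\chi).
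\]
By Parseval, the expectation over $S$ in~\eqref{eq:stable} equals $\sum_\chi p_\chi(\omega_1)q_\chi(\omega_2)$, where
\[
p_\chi(\omega_1)=\big|\inner{f_{\overline I\to\tilde u_1}}{\chi\circ\sigma}\big|^2\,\big|\widehat{G_{\omega_1}}(\chi)\big|^2,
\qquad
q_\chi(\omega_2)=\big|\widehat{G'_{\omega_2}}(\chi)\big|^2.
\]

\paragraph{Removing the dependence on the restriction.}
By Parseval and $1$-boundedness, $\sum_\chi p_\chi\leq1$ and $\sum_\chi q_\chi\leq1$ pointwise. Also $\E[p_\chi]\leq\norm{\Pj_\chi f}_2^2$, because $\tilde u_1\sim\mu_x^{\overline I}$. For each $I$, apply Lemma~\ref{lem:sse} on the coordinates $\overline I$, with $\eta=\beta$ and with $\nu'$ viewed as a distribution over $\Sigma^{s+1}\times\Sigma^{k-s-1}$. For a constant $c\in(0,1)$, the left hand side of~\eqref{eq:stable} is then at most
\[
\E_I\Big[\max_\chi\norm{\Pj_\chi f}_2^{2c}\Big]\leq\Big(\E_I\Big[\max_\chi\norm{\Pj_\chi f}_2^{2}\Big]\Big)^c.\qedhere
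\]
\end{proof}

\section{The Global Structural Result: Proof of Theorem~\ref{thm:main}}\label{sec:global}
We use the embedding from Lemma~\ref{lem:group}. For each $I$, let $\chi^I\in\widehat H^I$ attain the maximum in Lemma~\ref{lem:local}, and put $W(I)=\norm{\Pj_{\chi^I}f}_2\in[0,1]$.

\subsection{The Local Characters Agree}
Let $\psi,\psi'$ be distinct characters of $H$. The function $(\psi\overline{\psi'})\circ\sigma$ equals $1$ at $x^\star$. Since $\sigma(\Sigma)$ generates $H$, at some other letter it equals a different $\card{H}$-th root of unity. Both letters have probability at least $\alpha$, so $\card{\inner{\psi\circ\sigma}{\psi'\circ\sigma}}\leq\lambda$ for a constant $\lambda<1$.

The product of the projections onto two unit vectors has norm equal to the absolute value of their inner product. Multiplying over the coordinates, we get
\[
\norm{\Pj_{\chi^J}\Pj_{\chi^I}}\leq\lambda^{\Delta(\chi^I,\chi^J)},
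\qquad\text{and so}\qquad
\big|\inner{\Pj_{\chi^I}f}{\Pj_{\chi^J}f}\big|\leq W(I)W(J)\lambda^{\Delta(\chi^I,\chi^J)}.
\]
By Lemma~\ref{lem:local} and Cauchy--Schwarz, for independent $I,J\subseteq_\beta[n]$,
\[
\eps^{O(1)}\leq\Big\langle\E_I[\Pj_{\chi^I}f],f\Big\rangle^2\leq\Big\|\E_I[\Pj_{\chi^I}f]\Big\|_2^2\leq\E_{I,J}\big[W(I)\lambda^{\Delta(\chi^I,\chi^J)}\big].
\]
Theorem~\ref{thm:dp} therefore gives $\chi\in\widehat H^n$ with
\begin{equation}\label{eq:glued}
\E_I\big[W(I)2^{-\Delta(\chi^I,\chi)}\big]\geq\eps^{O(1)}.
\end{equation}

\subsection{Extracting the Low-degree Function}
Choose $I\subseteq_\beta[n]$, and form $I'$ by keeping each element of $I$ with probability $1/2$, so that $I'\subseteq_{\beta/2}[n]$. With probability $2^{-\Delta(\chi^I,\chi)}$, the strings $\chi$ and $\chi^I$ agree on $I'$. In that case $\Pj_{\chi|_{I'}}\succeq\Pj_{\chi^I}$. By Cauchy--Schwarz and~\eqref{eq:glued},
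\[
\E_{I'}\norm{\Pj_{\chi|_{I'}}f}_2^2\geq\E_I\big[W(I)^22^{-\Delta(\chi^I,\chi)}\big]\geq\zeta
\]
for some $\zeta=\eps^{O(1)}$.

Let $f'=f\cdot\overline{\chi\circ\sigma}$. Then $\norm{\Pj_{\chi|_{I'}}f}_2^2$ is the inner product of $f'$ with its average over the coordinates in $I'$. Taking the expectation over $I'$ gives
\[
\sum_j(1-\beta/2)^j\norm{f'^{=j}}_2^2=\inner{f'}{\T_{1-\beta/2}^{\otimes n}f'}\geq\zeta.
\]
For $d=\lceil(2/\beta)\ln(2/\zeta)\rceil=O(\log(1/\eps))$, the terms with $j>d$ contribute at most $\zeta/2$. Hence $f'^{\leq d}=\sum_{j\leq d}f'^{=j}$ has squared norm at least $\zeta/2$. The function $L=\overline{f'^{\leq d}}/\norm{f'^{\leq d}}_2$ has degree at most $d$ and norm $1$, and
\[
\E\Big[f(x)L(x)\prod_{i=1}^n\overline{\chi_i}(\sigma(x_i))\Big]=\norm{f'^{\leq d}}_2\geq\sqrt{\zeta/2}\geq\eps^{O(1)}.
\]
This proves Theorem~\ref{thm:main}, with the characters $\overline{\chi_1},\ldots,\overline{\chi_n}$.\qed

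\section{Proof of Theorem~\ref{thm:dp}}\label{sec:dp}
In this section the implied constants depend only on $\beta$ and $\lambda$. Unless stated otherwise, $I,I',J\subseteq_\beta[n]$ are independent. We find a distribution of sets whose strings nearly agree in pairs, and then decode by plurality.

\subsection{Finding Sets that Agree in Pairs}
Put $K_J(I)=W(I)\lambda^{\Delta(\chi^I,\chi^J)}$ and $\theta=(1-\beta+\beta\lambda)^{-1}>1$. Fix $I,I'$, and let $D$ be the set of coordinates on which $\chi^I$ and $\chi^{I'}$ disagree. At each $i\in D\cap J$, the string $\chi^J$ disagrees with at least one of them. Hence
\[
\E_J[K_J(I)K_J(I')]\leq\E_J\big[\lambda^{\card{D\cap J}}\big]=\theta^{-\card{D}}.
\]
Consequently, the quantities
\[
M_J=\E_I[K_J(I)],\qquad Z_J=\E_{I,I'}\big[K_J(I)K_J(I')\,\theta^{\Delta(\chi^I,\chi^{I'})}\big]
\]
satisfy $\E_J[M_J]\geq\xi$ and $\E_J[Z_J]\leq1$. Fix $J$ with $M_J-\frac\xi2Z_J\geq\frac\xi2$. Then $M_J\geq\xi/2$, and since $M_J\leq1$ we also have $Z_J\leq2/\xi$.

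Let $\mathcal{D}$ be the distribution whose density with respect to $I\subseteq_\beta[n]$ is $K_J(I)/M_J$. This density is at most $2W(I)/\xi$. For independent $I,I'\sim\mathcal{D}$, the expectation of $\theta^{\Delta(\chi^I,\chi^{I'})}$ is $Z_J/M_J^2\leq8/\xi^3$. By Jensen's inequality,
\begin{equation}\label{eq:pairs}
\E_{I,I'\sim\mathcal{D}}\big[\Delta(\chi^I,\chi^{I'})\big]=O(\log(1/\xi)).
\end{equation}

\subsection{Plurality Decoding}
Let $Q$ be the set of coordinates $i$ with $\Pr_{I\sim\mathcal{D}}[i\in I]<\beta/2$. By Jensen's inequality and the bound on the density,
\[
2^{-\beta\card{Q}/2}\leq\E_{I\sim\mathcal{D}}\big[2^{-\card{I\cap Q}}\big]\leq\frac2\xi(1-\beta/2)^{\card{Q}}\leq\frac2\xi e^{-\beta\card{Q}/2}.
\]
Since $e>2$, this gives $\card{Q}=O(\log(1/\xi))$.

For each $i\in[n]$, choose $\chi_i\in X$ to minimize
\[
\pi_i=\Pr_{I\sim\mathcal{D}}\big[i\in I\text{ and }\chi^I_i\neq\chi_i\big].
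\]
By minimality, for any fixed $I'\ni i$, the strings $\chi^I$ and $\chi^{I'}$ disagree at $i$ with probability at least $\pi_i$ over $I\sim\mathcal{D}$. So each $i\notin Q$ contributes at least $\beta\pi_i/2$ to the left hand side of~\eqref{eq:pairs}. It follows that
\[
\E_{I\sim\mathcal{D}}\big[\Delta(\chi^I,\chi)\big]=\sum_i\pi_i\leq\card{Q}+\frac2\beta\E_{I,I'\sim\mathcal{D}}\big[\Delta(\chi^I,\chi^{I'})\big]=O(\log(1/\xi)).
\]
Using the bound on the density and Jensen's inequality once more,
\[
\E_{I\subseteq_\beta[n]}\big[W(I)2^{-\Delta(\chi^I,\chi)}\big]\geq\frac\xi2\E_{I\sim\mathcal{D}}\big[2^{-\Delta(\chi^I,\chi)}\big]\geq\xi^{O(1)}.
\]
This proves Theorem~\ref{thm:dp}.\qed

\end{document}
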